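\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]

\newcommand{\bfs}{\mathbf{s}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\bfy}{\mathbf{y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Finite $p$-Groups That Asymptotically Attain the\\
Golod--Shafarevich Bound in Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the Golod--Shafarevich inequality, a presentation of a finite $p$-group
with $d$ generators and relators of depth at least $m$ has at least
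$d^m(m-1)^{m-1}/m^m$ relators. Wisliceny (1981) showed that this is
asymptotically optimal for $m=2$. We prove that it is asymptotically optimal
for every $m$, and also when $d$ is fixed and $m$ grows. For relators of
several bounded depths, we prove a converse of the inequality that loses only
a bounded number of generators. The same results hold for Lie algebras and
associative algebras over any field. The relations are built from
cross-bifix-free codes.
\end{abstract}

\section{Introduction}

A group or an algebra with few defining relations must be infinite. Golod and
Shafarevich \cite{gs} made this principle quantitative in their solution of
the class field tower problem, and their inequality soon led to the solutions
of the Kurosh problem and the general Burnside problem as well (see the survey
\cite{ershov}). In the form due to Vinberg \cite{vinberg} and Koch
\cite{koch}, it states that if a finite $p$-group has a presentation with $d$
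generators and $r_j$ relators of depth $j$, then
\begin{equation}\label{eq:gs}
1-d\tau+\sum_{j\ge2} r_j\tau^j>0\qquad\text{for all }0<\tau<1.
\end{equation}
Thus deep relators count for less than shallow ones. This feature matters in
number theory, where the relators of a Galois group are sometimes known to be
deep \cite{mcleman}. If all relators have depth at least $m$, then
\eqref{eq:gs} shows that their number is at least $c_md^m$, where
$$
c_m=\frac{(m-1)^{m-1}}{m^m}.
$$

Whether this bound is optimal has been studied since Kostrikin
\cite{kostrikin} constructed finite $p$-groups with about $d^2/3$ relators.
Wisliceny showed that $c_2=1/4$ is the correct constant, first for $p$-groups
and Lie algebras \cite{wis81} and then for associative algebras \cite{wis90}.
Iyudu and Shkarin improved the lower order term for associative algebras
\cite{is12}, and obtained asymptotically optimal quadratic algebras with a
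prescribed index of nilpotency \cite{is17}. These results all concern $m=2$.
We know of no earlier construction that attains the constant $c_m$ for any
$m\ge3$, in any of the three settings.

The constant $c_m$ also occurs in the theory of synchronization. Levenshtein
\cite{lev} proved that a cross-bifix-free code of length $m$ over $d$ letters
has at most $c_md^m$ words. Chee, Kiah, Purkayastha and Wang \cite{ckpw}
studied codes whose size is within a constant factor of this bound. Their idea
is to begin each word with a marker, to forbid the marker in the rest of the
word, and to tune the rarity of the marker to the length. Codes of this shape
go back to Gilbert \cite{gilbert} and Levenshtein, and Blackburn
\cite{blackburn} extended them by partitioning the alphabet. Anick
\cite{anick} found a link with algebra: when the words of a cross-bifix-free
code are taken as relations, the power series form of the Golod--Shafarevich
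inequality is an equality. These algebras are infinite-dimensional.

Here we use marker codes to force finiteness. We let the set of markers grow
from the empty set to the whole alphabet, and we superimpose all the resulting
codes in one system of relations. The system has essentially the size of the
largest code alone. For a small alphabet, the words of the code in
\cite{ckpw} serve as the letters of a large one. This determines the
asymptotic number of relations in every degree.

\begin{thm}\label{thm:main}
For $d,m\ge2$, let $r(d,m)$ be the least number of relators of depth at least
$m$ that define a finite $p$-group on $d$ generators. Then
\begin{align}
c_md^m\le r(d,m)&\le c_m(d+1)^m+d,\label{eq:large-d}\\
r(d,m)&\le\Big(1+\frac{C\ln m}{\sqrt m}\Big)c_md^m,\label{eq:large-m}
\end{align}
where $C$ is an absolute constant. Consequently,
\begin{equation}\label{eq:limit}
\lim_{d+m\to\infty}\frac{r(d,m)}{c_md^m}=1.
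\end{equation}
The same holds for the least number of homogeneous relations of degree $m$
that define a finite-dimensional Lie algebra, or a finite-dimensional
associative algebra, over any field. For algebras the term $+d$ in
\eqref{eq:large-d} can be omitted.
\end{thm}

For example, $r(d,3)\sim4d^3/27$ and $r(2,m)\sim2^m/(em)$. For relators of
different depths we obtain the following converse of \eqref{eq:gs}. The type of
a presentation is defined in Section~\ref{sec:notation}.

\begin{thm}\label{thm:mixed}
Let $d,M\ge2$, and let $r_2,\dots,r_M$ be nonnegative integers such that
$$
1-(d+M^24^M)\tau+\sum_{j=2}^Mr_j\tau^j>0\qquad\text{for all }0<\tau<1.
$$
Then some finite $p$-group has a presentation of type $(d;r_2,\dots,r_M)$. So
do some finite-dimensional Lie algebra and some finite-dimensional associative
algebra, over any field.
\end{thm}

Thus \eqref{eq:gs} determines the largest possible number of generators up to
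an error that depends only on $M$.

Section~\ref{sec:notation} fixes the terminology. Section~\ref{sec:construction}
gives the construction and derives the upper bound in \eqref{eq:large-d} and
Theorem~\ref{thm:mixed}. Section~\ref{sec:optimality} treats large $m$ and
completes the proof of Theorem~\ref{thm:main}. Four lemmas of a standard kind
are proved in the Appendix.

\section{Notations and definitions}\label{sec:notation}

We write $[a,b]=\{a,a+1,\dots,b\}$ and $[b]=[1,b]$. A prime $p$ and a field $K$
are fixed throughout.

\begin{defn}
A set of words of equal length is a \emph{cross-bifix-free code} if a nonempty
proper prefix of a codeword is never a suffix of a codeword.
\end{defn}

An \emph{algebra} is either a Lie algebra or an associative algebra without
identity over $K$, graded by the positive integers. In both cases we write the
product as juxtaposition. A \emph{monomial} is a product with any bracketing,
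and products without brackets are left-normed, so that
$z_1z_2z_3=(z_1z_2)z_3$. In a Lie algebra, multiplication by a fixed element is
a derivation. For subspaces $U$ and $B$, let $UB$ be the span of the products
of their elements, and put $UB^0=U$ and $UB^i=(UB^{i-1})B$. The subalgebra
generated by $B$ is $\gen B=\sum_{i\ge0}BB^i$. We denote by $F$ the free
algebra on generators $v_1,\dots,v_d$ of degree one.

Let $\Phi$ be the free pro-$p$ group of rank $d$, with lower central series
$\gamma_i(\Phi)$. An element has \emph{depth at least $j$} if it lies in the
Zassenhaus subgroup $\prod_{ip^s\ge j}\gamma_i(\Phi)^{p^s}$. All subgroups are
taken to be closed, and all group presentations are pro-$p$ presentations.

\begin{defn}
A presentation has \emph{type} $(d;r_2,\dots,r_M)$ if it has $d$ generators and
its relations can be divided into sets $R_2,\dots,R_M$ with $|R_j|\le r_j$ as
follows. For a group, the elements of $R_j$ have depth at least $j$. For an
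algebra, they are homogeneous elements of $F$ of degree $j$.
\end{defn}

\begin{thm}[Golod--Shafarevich, see {\cite[Secs.~2 and 3]{ershov}}]\label{thm:gs}
If a finite $p$-group or a finite-dimensional algebra has a presentation of
type $(d;r_2,\dots,r_M)$, then \eqref{eq:gs} holds.
\end{thm}

For a Lie algebra, one applies the inequality to the enveloping algebra, whose
Hilbert series converges on $(0,1)$. The next lemma reduces our upper bounds
for groups to those for Lie algebras.

\begin{lem}\label{lem:group}
Suppose that homogeneous relations $f_1,\dots,f_r$ of degree at least two
define a finite-dimensional Lie algebra over $\FF_p$ on $d$ generators. Then
there are elements $g_i\in\gamma_{\deg f_i}(\Phi)$ such that, for every
$s\ge1$, the $g_i$ and the $p^s$-th powers of the $d$ generators define a
finite $p$-group.
\end{lem}

It is also convenient to allow relations of degree less than $m$. The
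\emph{cost} of a set $R$ of homogeneous elements of $F$ is
$\sum_{f\in R}d^{-\deg f}$.

\begin{lem}\label{lem:pad}
Suppose that a set of homogeneous relations of degree at most $m$ has cost
$\kappa$ and defines a finite-dimensional quotient of $F$. Then some set of at
most $\kappa d^m$ homogeneous relations of degree exactly $m$ also defines a
finite-dimensional quotient of $F$.
\end{lem}

\section{A Construction of Finite-Dimensional Algebras}\label{sec:construction}

Consider the alphabet $[q]$, and assign a length $m_x\ge2$ to each letter $x$.
A word $\bfu=(x,\bfy)$ with $\bfy\in[q]^{m_x-1}$ is \emph{admissible} if
$$
x\le t(\bfu),\qquad\text{where } t(\bfu)=\min_i y_i.
$$
Suppose for a moment that all lengths equal $m$, and regard the letters
$1,\dots,a$ as markers. The words with $x\le a<t(\bfu)$ consist of a marker
followed by nonmarkers, and they form a cross-bifix-free code of size
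$a(q-a)^{m-1}$. As $a$ grows, words enter and leave this code. We let a word
that leaves pass its relation on to a word that enters later and resembles it.

\begin{defn}
Let $\bfu'=(x',\bfy')$ and $\bfu=(x,\bfy)$ be admissible words of the same
length. We say that $\bfu'$ \emph{precedes} $\bfu$ if $t(\bfu')<x$ and, for
each $i$, either $y_i'<x$ or $y'_i=y_i$. A \emph{chain} is a set of admissible
words such that, of any two of them, one precedes the other.
\end{defn}

Let $\nu_j(a)$ be the number of letters $x\le a$ with $m_x=j$.

\begin{prop}\label{prop:chains}
Let $j\ge2$, and let $r$ be an integer with $\nu_j(a)(q+1-a)^{j-1}\le r$ for
all $a\in[q]$. Then the admissible words of length $j$ can be partitioned into
at most $r$ chains.
\end{prop}

\begin{proof}
Form a network with layers $1,\dots,q$. The vertices of layer $a$ are the pairs
$(a,\bfy)$ with $\bfy\in[a,q]^{j-1}$. There is an arc from $(a,\bfy)$ to
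$(a+1,\bfy^+)$ if $y_i^+=y_i$ for all $i$ with $y_i\ne a$.

Choose a random path as follows. Start at a uniform vertex of layer $1$. To
leave layer $a<q$, replace each coordinate equal to $a$ by an independent
uniform element of $[a+1,q]$. By induction, the vertex visited in each layer is
uniform. Multiplying the probabilities by $r$ gives a flow of value $r$ that
sends $r/(q+1-a)^{j-1}\ge\nu_j(a)$ through each vertex of layer $a$. By the
integrality theorem for network flows \cite{ff}, integer lower bounds that are
met by a real flow of integer value are also met by an integer flow of that
value. Hence there is a list of $r$ paths from layer $1$ to layer $q$, with
repetitions allowed, such that each vertex of layer $a$ lies on at least
$\nu_j(a)$ of them.

Take the admissible words of length $j$ in order of nondecreasing first letter.
Assign $\bfu=(x,\bfy)$ to a path through the vertex $(x,\bfy)$ that has not yet
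received a word $\bfu'$ with $t(\bfu')\ge x$. To see that such a path exists,
suppose that a path through $(x,\bfy)$ has received $\bfu'=(x',\bfy')$ with
$t(\bfu')\ge x$. No coordinate of $\bfy'$ changes between layers $x'$ and $x$.
Hence $\bfy'=\bfy$, and so $x'<x$. There are only $\nu_j(x)-1$ such words
$\bfu'$, so some path through $(x,\bfy)$ is available.

Finally, suppose that $\bfu'$ and later $\bfu$ are assigned to the same path.
Then $t(\bfu')<x$, and a coordinate $y_i'\ge x$ does not change between layers
$x'$ and $x$. Thus $\bfu'$ precedes $\bfu$, and the words assigned to each path
form a chain.
\end{proof}

\noindent{\bf The construction:}
Let $n\ge2$ and put $m_x=n$ for all $x\in[q]$. Using
Proposition~\ref{prop:chains}, fix a partition $\mathcal P(q,n)$ of the
admissible words into chains, with
\begin{equation}\label{eq:count}
|\mathcal P(q,n)|\le\max_{a\in[q]}a(q+1-a)^{n-1}\le c_n(q+1)^n.
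\end{equation}
For each chain, impose the relation that the sum of its words is zero.
\medskip

As an example, for $q=n=3$ one may take the chains $\{111,233\}$,
$\{112,222,333\}$, $\{113,223\}$ and $\{131,232\}$, together with five
singletons. In Section~\ref{sec:optimality} each letter will stand for several
generators, so we state the result in that generality.

\begin{thm}\label{thm:finite}
Let $\Lambda$ be a finite set, and let $A$ be an algebra generated by
homogeneous elements $v_{x,\lambda}$, where $x\in[q]$ and $\lambda\in\Lambda$.
Suppose that
\begin{equation}\label{eq:relation}
\sum_{\bfu\in\Gamma}v_{u_1,\lambda_1}v_{u_2,\lambda_2}\cdots v_{u_n,\lambda_n}=0
\end{equation}
for all $\Gamma\in\mathcal P(q,n)$ and all
$\lambda_1,\dots,\lambda_n\in\Lambda$. Then $A$ is finite-dimensional.
\end{thm}

The proof rests on a finiteness criterion that allows unequal lengths.

\begin{lem}\label{lem:criterion}
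Let $A$ be an algebra generated by finite-dimensional graded subspaces
$V_1,\dots,V_q$. Put $B_a=V_a+\dots+V_q$ and $B_{q+1}=0$. Suppose that, whenever
$1\le x\le a\le q$,
\begin{equation}\label{eq:criterion}
V_xB_a^{m_x-1}\subseteq
\Big\langle B_{a+1}+\sum_{x'<x}\ \sum_{i=0}^{m_{x'}-2}V_{x'}B_a^{i}\Big\rangle .
\end{equation}
Then $A$ is finite-dimensional.
\end{lem}

\begin{proof}
We show by downward induction on $a$ that $\gen{B_a}$ is finite-dimensional.
This is trivial for $a=q+1$, and for $a=1$ it is the assertion. Fix $a\le q$,
and write $B=B_a$, $B'=B_{a+1}$ and $Q=\gen{B'}$. By induction there is an
$N\ge0$ such that $Q$ is zero in all degrees above $N$.

\emph{Step 1: weights.}
List the spaces $V_xB^i$, for $x\le a$ and $0\le i\le m_x-2$, as
$U_1,U_2,\dots$, in order of increasing $x$ and, for each $x$, of decreasing
$i$. Then
$$
U_hB\subseteq\gen{B'+U_1+\dots+U_{h-1}}.
$$
Indeed, $U_hB=U_{h-1}$ if $i<m_x-2$, and \eqref{eq:criterion} applies if
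$i=m_x-2$.

Consider monomials in which each factor is a homogeneous element of a specified
space among $B',U_1,U_2,\dots$. Give a factor from $B'$ the weight $0$ and a
factor from $U_h$ a weight $\alpha_h$, and give a monomial the sum of the
weights of its factors. We choose the positive integers $\alpha_h$ in turn. The
space $U_hB$ is finite-dimensional, so it lies in the span of finitely many
monomials with factors from $B',U_1,\dots,U_{h-1}$. We take $\alpha_h$ larger
than all of their weights.

Let $L_\omega$ be the span of the monomials of weight at most $\omega$, and let
$P_\omega$ be the span of those among them with no factor from $B'$. These are
graded subspaces, with $L_0=Q$, $P_0=0$ and $\bigcup_\omega L_\omega=A$. Since
$U_hB\subseteq L_{\alpha_h-1}$, we have
\begin{equation}\label{eq:drop}
P_\omega B\subseteq L_{\omega-1}\qquad(\omega\ge1).
\end{equation}
In the associative case we apply $B$ to the last factor of a monomial. In the
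Lie case we apply it to each factor in turn, by the derivation rule.

\emph{Step 2: a normal form.}
We claim that $L_\omega=Q+P_\omega+QP_\omega$ in the associative case, and that
$L_\omega=Q+P_\omega$ in the Lie case. Both hold for $\omega=0$, and we use
induction on $\omega$.

In the associative case, a monomial that is not of one of the three stated
shapes has a factor from some $U_h$ immediately followed by a factor from
$B'\subseteq B$. It therefore lies in $L_{\omega-1}$.

In the Lie case, \eqref{eq:drop} and the induction hypothesis show that
$Q+P_{\omega'}$ is stable under multiplication by $B'$, and hence by $Q$, for
every $\omega'\le\omega$. It follows that
$(Q+P_{\omega_1})(Q+P_{\omega_2})\subseteq Q+P_\omega$ whenever
$\omega_1+\omega_2\le\omega$. By induction on the number of factors, every
monomial of weight at most $\omega$ lies in $Q+P_\omega$.

\emph{Step 3: descent.}
Let $z\in L_\omega$ be homogeneous of degree above $N$. If $\omega=0$, then
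$z=0$. If $\omega\ge1$, the summand $Q$ in Step 2 does not contribute to $z$,
so \eqref{eq:drop} gives $zB\subseteq L_{\omega-1}$. Multiplication by $B$
raises degrees, so we may iterate, and we obtain $zB^\omega=0$.

The graded space $BB^N$ is finite-dimensional and lies in degrees above $N$. It
is contained in some $L_\omega$, and so $BB^{N+\omega}=0$. Hence $\gen B$ is
finite-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $V_x$ be the span of the elements $v_{x,\lambda}$, $\lambda\in\Lambda$. We
verify \eqref{eq:criterion}. For $x\le a$, the space $V_xB_a^{n-1}$ is spanned
by products that belong to admissible words $\bfu=(x,\bfy)$ with
$t(\bfu)\ge a$. By \eqref{eq:relation}, it suffices to show that a product
belonging to any other word $\bfu'$ in the chain of $\bfu$ lies in the
right-hand side of \eqref{eq:criterion}.

If $\bfu$ precedes $\bfu'$, then all letters of $\bfu'$ exceed $t(\bfu)\ge a$,
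and the product lies in $\gen{B_{a+1}}$.

Suppose that $\bfu'$ precedes $\bfu$. Call a factor \emph{low} if its letter is
less than $x$. Since $t(\bfu')<x$, the first factor and at least one other
factor are low. Any factor that is not low has a letter $y_i\ge a$, and so lies
in $B_a$. Define a \emph{block} to be a left-normed product of one low factor
followed by factors from $B_a$.

The product is a linear combination of monomials in blocks, each of which uses
the same $n$ factors. In the associative case we cut before each low factor. In
the Lie case this is Lazard elimination, and it holds for every monomial with a
low factor, by induction on the length. If both halves of the monomial contain
low factors, we apply the induction to each half. If one half contains none,
multiplication by that half is a linear combination of successive
multiplications by its factors. Each of these is a derivation that lengthens
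one block in each term.

As there are at least two low factors, every block lies in some $V_{x'}B_a^i$
with $x'<x$ and $i\le n-2$. This proves \eqref{eq:criterion}.
\end{proof}

\begin{cor}\label{cor:large-d}
We have $r(d,m)\le c_m(d+1)^m$ for algebras, and $r(d,m)\le c_m(d+1)^m+d$ for
$p$-groups.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:finite} and \eqref{eq:count} with $q=d$, $n=m$ and
$|\Lambda|=1$. For groups, use Lemma~\ref{lem:group} with $p^s\ge m$.
\end{proof}

Table~\ref{tab:cubic} gives some values for Lie algebras with cubic relations.
Its last column is the dimension of the space of all cubic Lie polynomials.

\begin{table}[!h]
\caption{Numbers of cubic relations for a finite-dimensional Lie algebra}
\label{tab:cubic}
\centering
\begin{tabular}{|rrrr|}
\hline
$d$ & Lower bound $\lceil4d^3/27\rceil$ & Eq.~\eqref{eq:count} & $(d^3-d)/3$\\
\hline
8   & 76      & 108     & 168\\
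20  & 1186    & 1372    & 2660\\
50  & 18519   & 19652   & 41650\\
200 & 1185186 & 1203052 & 2666600\\
\hline
\end{tabular}
\end{table}

\subsection{Relations of several degrees}

With unequal lengths, a block in the proof of Theorem~\ref{thm:finite} may be
too long for its first letter. We avoid blocks altogether by building the
chains over an alphabet with one extra letter.

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
Put $q=d+1$, $r_j'=\max\{0,r_j-j^2d^{j-1}\}$ and
$\varphi(b)=\sum_jr_j'b^{1-j}$. Taking $\tau=1/b$ in the hypothesis gives
$\sum_jr_jb^{1-j}\ge d+M^24^M-b$ for all real $b\ge1$. If also $b\ge d/4$, then
\begin{equation}\label{eq:phi}
\varphi(b)\ge d+M^24^M-b-\sum_{j=2}^Mj^24^{j-1}\ge d+2+M-b.
\end{equation}
If $1\le b<d/4$, then $\varphi(b)\ge2\varphi(d/2)\ge d+2+M$ by \eqref{eq:phi}.
Hence $\varphi(b)\ge d+2+M-b$ for all $b\ge1$. Taking $b=q+1-a$, we obtain
$$
\sum_{j=2}^M\Big\lfloor\frac{r_j'}{(q+1-a)^{j-1}}\Big\rfloor\ge a
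\qquad\text{for all }a\in[q].
$$
Each summand is nondecreasing in $a$. Choose $m_1,\dots,m_q$ in turn, taking
for $m_a$ any $j$ such that $\nu_j(a-1)$ is less than the $j$-th summand. Such
a $j$ exists because $\sum_j\nu_j(a-1)=a-1$. Then
$\nu_j(a)(q+1-a)^{j-1}\le r_j'$ for all $a$ and $j$. By
Proposition~\ref{prop:chains}, we can partition the admissible words of length
$j$ over $[q]$ into at most $r_j'$ chains.

Now let $\bfu=(x,\bfy)$ be an admissible word with all letters in $[d]$, and let
$v_\bfu\in F$ be the corresponding left-normed product. Call $\bfu$
\emph{regular} if no $y_i$ equals $t(\bfu)+1$. For a regular word, obtain
$\tilde\bfu=(x,\tilde\bfy)$ by adding $1$ to every $y_i$ that equals $t(\bfu)$.
The word $\tilde\bfu$ is admissible over $[q]$, and $t(\tilde\bfu)=t(\bfu)+1$.
The map $\bfu\mapsto\tilde\bfu$ is injective, since the coordinates that were
raised are exactly the minimal coordinates of $\tilde\bfy$. Impose the relations
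$$
\sum_{\bfu\text{ regular},\ \tilde\bfu\in\Gamma}v_\bfu=0
\quad\text{for each chain }\Gamma,
\qquad
v_\bfu=0\quad\text{for each irregular }\bfu.
$$

We verify \eqref{eq:criterion} for the $d$ spaces $V_x=Kv_x$. Let
$\bfu=(x,\bfy)$ be regular with $x\le a\le t(\bfu)$, and let
$\bfu'=(x',\bfy')$ be another word in its relation. If $\tilde\bfu$ precedes
$\tilde\bfu'$, then all letters of $\bfu'$ exceed $a$. If $\tilde\bfu'$ precedes
$\tilde\bfu$, then $x'\le t(\bfu')<x$. In that case a coordinate $y_i'\ge x$ was
not raised, so $y_i'=\tilde y_i'=\tilde y_i\ge t(\bfu)+1>a$. In both cases every
letter of $\bfu'$ is less than $x$ or greater than $a$. Thus
\eqref{eq:criterion} holds, and the algebra is finite-dimensional.

If $r_j'=0$, no letter has length $j$, and there are no relations of degree $j$.
Otherwise there are at most $(j-1)(j-2)d^{j-1}$ irregular words of length $j$,
and hence at most
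$$
r_j'+(j-1)(j-2)d^{j-1}\le r_j-d
$$
relations of degree $j$. This proves the theorem for algebras. Some $r_j'$ is
positive, which leaves room for the $d$ extra relators of
Lemma~\ref{lem:group}, with $p^s\ge M$. This proves it for groups.
\end{proof}

\section{Asymptotic optimality for long relations}\label{sec:optimality}

Corollary~\ref{cor:large-d} is asymptotically optimal only when $m=o(d)$. The
best density of markers is about $1/m$, and single letters cannot provide such
a density when $d$ is small. We therefore use words as markers.

\begin{thm}\label{thm:large-m}
For algebras and for $p$-groups,
$r(d,m)\le\big(1+O(\ln m/\sqrt m)\big)c_md^m$.
\end{thm}

All implied constants in this section are absolute. We assume that $m$ exceeds
a suitable absolute constant, since for bounded $m$ the theorem follows from
Corollary~\ref{cor:large-d}. We first collect the properties of the markers.

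\subsection{Properties of the marker code}

Put $k=\lceil2\log_2m\rceil$ and $\rho=\lfloor d/2\rfloor/d$, so that
$1/3\le\rho\le1/2$. Let $\ell$ be the least integer with
$\rho^\ell\le1/(2k)$. Then $\rho^\ell>1/(6k)$ and $2\le\ell\le k-2$.

Consider the binary words of length $k$ that begin with $0^\ell1$, end with $1$,
and contain no other run of $\ell$ zeroes. They form a cross-bifix-free code
\cite{ckpw}. Indeed, a proper suffix ends with $1$ and does not contain
$0^\ell$, whereas a prefix that ends with $1$ contains $0^\ell$. Fix a map
$\pi:[d]\to\{0,1\}$ that sends exactly $\lfloor d/2\rfloor$ letters to $0$. As
in \cite{blackburn}, let $\cS\subseteq[d]^k$ be the preimage of the binary code
under $\pi$, applied letter by letter. The code $\cS$ is again
cross-bifix-free. Put $q=|\cS|$ and $\theta=q/d^k$. The union bound gives
\begin{equation}\label{eq:theta}
\frac1{48k}\le\rho^\ell(1-\rho)^2(1-k\rho^\ell)\le\theta\le\frac1{2k}.
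\end{equation}

Call a word over $[d]$ \emph{clear} if no $k$ consecutive letters of it form a
word of $\cS$. Let $h_id^i$ be the number of clear words of length $i$. The
proofs of the following two lemmas are in the Appendix.

\begin{lem}\label{lem:clear}
We have $h_i\le(1-\theta)^{i-k+1}$ for all $i\ge0$. For
$0\le\xi<1/(1-\theta)$,
$$
h(\xi):=\sum_{i\ge0}h_i\xi^i=\frac1{1-\xi+\theta\xi^k}.
$$
\end{lem}

Let $T$ be the free associative algebra with identity on $v_1,\dots,v_d$. We
identify the words over $[d]$ with its standard basis. Both the free Lie
algebra and the free associative algebra $F$ are subspaces of $T$.

\begin{lem}\label{lem:lift}
There are homogeneous elements $\sigma_1,\dots,\sigma_q\in F$ of degree $k$ such
that the graded quotient $\bar T=T/(\sigma_1,\dots,\sigma_q)$ is spanned by the
clear words.
\end{lem}

\subsection{An upper bound on $r(d,m)$}

\begin{proof}[Proof of Theorem~\ref{thm:large-m}]
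Define $\delta>0$ and $n$ by
$$
\delta^2\theta(m-k)=2\ln m,\qquad n=\lfloor(1-4\delta)\theta(m-k)\rfloor.
$$
By \eqref{eq:theta}, $\delta=O(\ln m/\sqrt m)$. In particular, $\delta\le1/8$
and $n\ge2$.

For a word $\bfw=(w_1,w_2,\dots)$ over $[d]$ and an element $z$, write $z\bfw$
for the left-normed product $zv_{w_1}v_{w_2}\cdots$. A \emph{pattern} with $i\ge1$
entries is a sequence $W=(\bfw_1,\dots,\bfw_i)$ of possibly empty words over
$[d]$. Its \emph{degree} is $ik$ plus the total length of its entries. It is
\emph{clear} if all of its entries are clear. For $\bfu\in[q]^i$, put
$$
z_\bfu(W)=(\sigma_{u_1}\bfw_1)(\sigma_{u_2}\bfw_2)\cdots(\sigma_{u_i}\bfw_i).
$$
This element is homogeneous and has the degree of $W$. Let $A$ be the quotient
of $F$ by the following relations, all of degree at most $m$.
\begin{itemize}
\item[(R1)] $v_b\bfw=0$, for $b\in[d]$ and all clear words $\bfw$ of length
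$m-1$.
\item[(R2)] $z_\bfu(W)=0$, for $1\le i\le n$, $\bfu\in[q]^i$ and all clear
patterns $W$ with $i$ entries and degree in $[m-k+1,m]$.
\item[(R3)] $\sum_{\bfu\in\Gamma}z_\bfu(W)=0$, for
$\Gamma\in\mathcal P(q,n)$ and all clear patterns $W$ with $n$ entries, empty
last entry and degree at most $m$.
\end{itemize}

\emph{Step 1: the markers as new generators.}
Let $A^{(i)}$ be the span in $A$ of the monomials in the $v_b$ and the
$\sigma_x$ that have at least $i$ factors of the second kind. Then $A^{(0)}=A$
and $A^{(i)}A^{(i')}\subseteq A^{(i+i')}$. Also $A^{(i)}$ is zero in degrees
below $ik$. Hence the algebra $\gr A=\bigoplus_iA^{(i)}/A^{(i+1)}$ has the same
dimension as $A$ in each degree. It is generated by the classes
$\bar v_b\in A^{(0)}/A^{(1)}$ and $\bar\sigma_x\in A^{(1)}/A^{(2)}$.

Let $T$ act on $\gr A$ on the right, with $v_b$ acting as multiplication by
$\bar v_b$. The element $\sigma_x$ acts as multiplication by its class in
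$A^{(0)}/A^{(1)}$, which is zero. So the action factors through $\bar T$. Define
$\bar z_\bfu(W)\in\gr A$ by the formula for $z_\bfu(W)$, with $\bar\sigma_x$ and
$\bar v_b$ in place of $\sigma_x$ and $v_b$. Then (R1)--(R3) hold for the barred
elements, because all terms of any one relation have the same number of factors
$\sigma_x$.

We use two reductions. First, by Lemma~\ref{lem:lift}, $\bar z_\bfu(W)$ is a
linear combination of elements $\bar z_\bfu(W')$, where $W'$ is clear and its
entries have the same lengths as those of $W$. The coefficients do not depend on
$\bfu$. Second, let $W^{(j)}$ be obtained from a pattern $W$ with $i$ entries by
appending the letter $b$ to the $j$-th entry. Then
\begin{equation}\label{eq:leibniz}
\bar z_\bfu(W^{(i)})=\bar z_\bfu(W)\,\bar v_b-\sum_{j<i}\bar z_\bfu(W^{(j)})
\end{equation}
in the Lie case. In the associative case the same formula holds without the sum.

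\emph{Step 2: $A$ is finite-dimensional.}
We first show that
\begin{equation}\label{eq:long}
\bar z_\bfu(W)=0\quad\text{if $W$ has at most $n$ entries and degree above $m-k$.}
\end{equation}
Use induction on the degree and, for a fixed degree, on the length of the last
entry. If the degree is at most $m$, apply the first reduction and (R2). Let the
degree exceed $m$. If the last entry is empty, deleting it leaves a pattern of
degree above $m-k$, to which the induction applies. If it is nonempty, apply
\eqref{eq:leibniz}. Every term on the right then vanishes by induction.

Next we show that
\begin{equation}\label{eq:all}
\sum_{\bfu\in\Gamma}\bar z_\bfu(W)=0
\quad\text{for all $\Gamma\in\mathcal P(q,n)$ and all $W$ with $n$ entries.}
\end{equation}
By \eqref{eq:leibniz} and induction on the length of the last entry, we may
assume that this entry is empty. By the first reduction, we may also assume that
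$W$ is clear. Now (R3) applies if the degree is at most $m$, and \eqref{eq:long}
applies otherwise.

Let $E$ be the subalgebra of $\gr A$ generated by all the elements
$\bar\sigma_x\bfw$. By \eqref{eq:long}, we need only the words $\bfw$ in the
finite set $\Lambda$ of words of length at most $m-k$. Equation \eqref{eq:all}
is then the hypothesis of Theorem~\ref{thm:finite}, so $E$ is
finite-dimensional. The subalgebra $H=A^{(0)}/A^{(1)}$ is zero in degree $m$, by
Lemma~\ref{lem:lift} and (R1). It is generated in degree one, so it is
finite-dimensional too. Finally, $E\bar v_b\subseteq E$ for all $b$, and hence
$EH\subseteq E$. Therefore $\gr A=H+E$ in the Lie case and $\gr A=H+E+HE$ in the
associative case. Thus $A$ is finite-dimensional.

\emph{Step 3: the cost.}
By Lemma~\ref{lem:clear}, the cost of (R1) is at most
$h_{m-1}\le e^{-\theta(m-k)}\le m^{-3}$.

For (R2), put $\xi=1+\delta\theta<1/(1-\theta)$. Lemma~\ref{lem:clear} gives
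$$
\theta\xi^kh(\xi)=\frac1{1-\delta\xi^{-k}}\le\frac1{1-\delta}.
$$
Every relation in (R2) has degree above $m-k$, so the cost of (R2) is at most
$$
\xi^{-(m-k)}\sum_{i=1}^n\big(\theta\xi^kh(\xi)\big)^i
\le n(1-\delta)^{-n}(1+\delta\theta)^{-(m-k)}.
$$
We have $-\ln(1-\delta)\le\delta(1+\delta)$ and
$\ln(1+\delta\theta)\ge\delta\theta(1-\delta)$. The last expression is therefore
at most
$$
m\exp\Big(\delta\theta(m-k)\big[(1-4\delta)(1+\delta)-(1-\delta)\big]\Big)
\le m\,e^{-2\delta^2\theta(m-k)}=m^{-3}.
$$

By \eqref{eq:count} and $h(1)=1/\theta$, the cost of (R3) is at most
$$
c_n(q+1)^nd^{-nk}h(1)^{n-1}=c_n\theta\Big(1+\frac1q\Big)^n .
$$
Here $n/q\le m/d^k\le1/m$ and $c_n\le1/(e(n-1))$. Moreover, \eqref{eq:theta}
gives $n-1\ge\theta m\big(1-O(\ln m/\sqrt m)\big)$. Since $c_m\ge1/(em)$, the
total cost of (R1)--(R3) is at most $\big(1+O(\ln m/\sqrt m)\big)c_m$.

Lemma~\ref{lem:pad} now gives the theorem for algebras. For groups,
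Lemma~\ref{lem:group} adds $d\le2^{1-m}d^m$ relators, which the error term
absorbs.
\end{proof}

\subsection{The lower bound and the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:gs} and continuity, $1-d\tau+r(d,m)\tau^m\ge0$ for
$0<\tau\le1$. The choice $\tau=m/((m-1)d)$ gives the classical bound
$r(d,m)\ge c_md^m$. The upper bounds are Corollary~\ref{cor:large-d} and
Theorem~\ref{thm:large-m}. Given $\varepsilon>0$, \eqref{eq:large-m} bounds the
ratio in \eqref{eq:limit} by $1+\varepsilon$ for all $d$ and all but finitely
many $m$. For each remaining $m$, \eqref{eq:large-d} does so for all but
finitely many $d$.
\end{proof}

\subsection{Comparison to earlier results}

An immediate way to obtain a finite $p$-group is to use all basic commutators of
weight $m$, together with powers of the generators. This takes about $d^m/m$
relators. For associative algebras, the smallest unavoidable sets of words of
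length $m$ also have about $d^m/m$ elements \cite{myk}. These numbers exceed the
lower bound by the factor $(1+1/(m-1))^{m-1}$, which tends to $e$. Applying
Lemma~\ref{lem:pad} to Wisliceny's quadratic algebras gives about $d^m/4$
relations, which for $m=3$ still exceeds the lower bound by the factor $27/16$.
Theorem~\ref{thm:main} removes these factors.

For $m=2$, Theorem~\ref{thm:main} recovers Wisliceny's asymptotic results, and
we claim nothing new in that case. The device of summing monomials along chains
is due to Iyudu and Shkarin \cite{is17}, who developed it from Wisliceny's
binomial relations. Up to reversal of the words, their partial order is our
relation of precedence for words of length two. For longer words, we require in
addition that large letters be inherited along a chain.
Proposition~\ref{prop:chains} shows that this requirement does not increase the
number of chains, and Lemma~\ref{lem:criterion} then treats Lie algebras and
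associative algebras together.

\section{Conclusion}

The Golod--Shafarevich bound gives the correct asymptotic number of relations in
every degree, for finite $p$-groups, Lie algebras and associative algebras. For
relations of several bounded degrees, it gives the correct number of generators
up to an additive constant. We have not determined the exact value of $r(d,m)$
for $m\ge3$, and we do not know whether the constant in Theorem~\ref{thm:mixed}
can be made independent of $M$.

\appendix

We prove the four auxiliary lemmas in the order in which they were stated.

\begin{proof}[Proof of Lemma~\ref{lem:group}]
Write $f_i$ as a combination of Lie monomials with integer coefficients, and let
$g_i$ be the corresponding product of powers of group commutators. Let $G$ be
the pro-$p$ group defined by the stated relators. The commutator makes
$$
\bigoplus_{j\ge1}\gamma_j(G)/\gamma_j(G)^p\gamma_{j+1}(G)
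$$
a Lie algebra over $\FF_p$. It is generated by the images of the $d$ generators,
and these images satisfy $f_1,\dots,f_r$. So its $j$-th component is zero for
some $j$. The abelian pro-$p$ group $\gamma_j(G)/\gamma_{j+1}(G)$ then has
trivial Frattini quotient, and is therefore trivial. The lower central series of
a pro-$p$ group has trivial intersection, so $\gamma_j(G)=1$.

The abstract subgroup generated by the $d$ generators is thus nilpotent and is
generated by finitely many elements of finite order. Hence it is finite. It is
dense in $G$, so $G$ is finite.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pad}]
Let $V$ be the span of the generators. Replace each relation $f$ of degree $j$ by
the $d^{m-j}$ products $fv_{b_1}\cdots v_{b_{m-j}}$. Let $I$ and $I'$ be the
ideals generated by the old and the new relations. In the Lie case, $I$ is the
sum of the spaces $fV^i$. In the associative case, it is the left ideal
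generated by these spaces. In both cases $IV^m\subseteq I'$. If $I$ contains the
component of $F$ of degree $N$, then $I'$ contains the component of degree
$N+m$, and hence all higher components.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clear}]
We have $h_i=1$ for $i<k$. Let $i\ge k$, and consider the words of length $i$
that are not clear but whose prefix of length $i-1$ is clear. Each of them is a
clear word of length $i-k$ followed by a word of $\cS$. Conversely, every such
concatenation has a clear prefix of length $i-1$, because two occurrences of
words of $\cS$ cannot overlap. Hence
$$
h_i=h_{i-1}-\theta h_{i-k}.
$$
The sequence is nonincreasing, so $h_i\le(1-\theta)h_{i-1}$ for $i\ge k$. This
gives the bound on $h_i$ and the convergence of $h(\xi)$. The recurrence gives
$(1-\xi+\theta\xi^k)h(\xi)=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
In the associative case, take the words of $\cS$ themselves. In the Lie case we
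use the standard bracketing of Lyndon words. A word is \emph{Lyndon} if it is
lexicographically strictly smaller than each of its nontrivial rotations. Every
Lyndon word of length at least two is a concatenation of two Lyndon words
\cite[Ch.~5]{reut}. For $\bfs\in\cS$, the binary word $\pi(\bfs)$ is Lyndon,
because it begins with $0^\ell$ and none of its nontrivial rotations does.

Define a Lie monomial $\sigma(\bfs)$ for every word $\bfs$ over $[d]$ such that
$\pi(\bfs)$ is Lyndon. For a letter $b$, put $\sigma(b)=v_b$. For a longer word,
write $\bfs=\bfs'\bfs''$ with $\pi(\bfs')$ and $\pi(\bfs'')$ Lyndon, and put
$$
\sigma(\bfs)=\sigma(\bfs')\sigma(\bfs'')-\sigma(\bfs'')\sigma(\bfs'),
$$
where the products are taken in $T$. Since $\pi(\bfs''\bfs')>\pi(\bfs)$,
induction shows that $\sigma(\bfs)-\bfs$ is a combination of words $\bfw$ of the
same length with $\pi(\bfw)>\pi(\bfs)$.

Let $\sigma_1,\dots,\sigma_q$ be the elements $\sigma(\bfs)$ with $\bfs\in\cS$.
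In $\bar T$, a word that is not clear is a combination of words of the same
length with lexicographically larger images under $\pi$. There are finitely many
words of each length, so repeating this substitution ends in a combination of
clear words.
\end{proof}

\end{document}
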